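\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\ball}{\overline{\mathbb{H}}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\UNil}{UNil}
\DeclareMathOperator{\Wh}{Wh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title[Equivariant extension, Nil-terms and orientability]{Equivariant extension of quasiconformal maps, Nil-terms and orientability}
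\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 5$ we construct a bi-Lipschitz homeomorphism of $S^n$ which commutes with an infinite dihedral group of M\"obius transformations and has no equivariant extension to a homeomorphism of the ball. So in these dimensions the extension theorem of Tukia and V\"ais\"al\"a has no equivariant version, and there is no conformally natural homeomorphic extension in the sense of Douady and Earle. We also give non-elementary examples. For an infinite cyclic group of dilations every single map extends, but for $n\ge6$ the extensions cannot be chosen continuously and compatibly with an inversion. Both obstructions lie in Nil-terms, and both arise because a generator of an infinite cyclic group is conjugated to its inverse.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Motivation}

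Let $\ball=\IH^{n+1}\cup S^n$ be compactified hyperbolic space. We let M\"obius transformations of $S^n$, which may reverse the orientation, act on $\ball$ by their Poincar\'e extensions. Every quasiconformal homeomorphism of $S^n$ extends to a quasiconformal homeomorphism of $\ball$. This is due to Beurling--Ahlfors, Ahlfors and Carleson for $n=1,2,3$, and to Tukia--V\"ais\"al\"a~\cite{TV} in general. To compare the quotients of $\IH^{n+1}$ by two quasiconformally conjugate Kleinian groups, one needs an extension which respects the groups.

\begin{question}[Equivariant extension problem]\label{que:main}\
\begin{enumerate}[(i)]
\item Let $\Gamma$ be a discrete M\"obius group and let $f$ be a quasiconformal homeomorphism of $S^n$ such that $f\Gamma f^{-1}$ is again a M\"obius group. Does $f$ extend to an equivariant quasiconformal homeomorphism of $\ball$, or at least to an equivariant homeomorphism?
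\item Can one assign to each quasiconformal $f$ a homeomorphism $E(f)$ of $\ball$ extending $f$ in a \emph{conformally natural} way, i.e., such that $E(\alpha f\beta)=\alpha E(f)\beta$ for all M\"obius transformations $\alpha,\beta$?
\end{enumerate}
\end{question}

For $n=1$ part~(i) was solved by Tukia~\cite{Tukia}, and both parts by Douady--Earle~\cite{DE}. For $n=2$ part~(i) has a positive answer by work of Reimann~\cite{Reimann} and Thurston, see also~\cite{McMullen}. In all dimensions~\cite{Tukia} and~\cite{DE} provide equivariant continuous extensions, which are homeomorphisms if the dilatation of $f$ is close to $1$. The harmonic extension of Lemm--Markovic~\cite{LM} and Benoist--Hulin~\cite{BH} is conformally natural as well. For large dilatation none of these constructions guarantees injectivity. If $\Gamma$ is torsionfree and convex cocompact and $n\ge4$, an equivariant homeomorphism is supplied by topological rigidity~\cite{BL}. To our knowledge neither part of Question~\ref{que:main} has been decided for any $n\ge3$.

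We answer both parts in the negative for all $n\ge5$. Our methods do not decide the cases $n=3,4$.

\subsection{Conjugacies without equivariant extension}

\begin{theorem}[Failure of equivariant extension]\label{the:main}
Let $n\ge5$.

Then there are a discrete infinite dihedral M\"obius group $\Gamma$ and an orientation preserving bi-Lipschitz homeomorphism $f$ of $S^n$ with the following properties:
\begin{enumerate}[(i)]
\item $f$ commutes with every element of $\Gamma$ and is a diffeomorphism away from the two limit points;
\item No homeomorphism of $\ball$ extending $f$ commutes with $\Gamma$.
\end{enumerate}
In fact, in the group of bi-Lipschitz homeomorphisms commuting with $\Gamma$, those with an equivariant homeomorphic extension form a subgroup of infinite index. For $n\equiv0,1 \bmod 4$ the group $\Gamma$ preserves the orientation.
\end{theorem}

We prove this in Section~\ref{sec:relative}. The phenomenon is not confined to elementary groups, as we show in Section~\ref{sec:nonelementary}.

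\begin{theorem}[Non-elementary examples]\label{the:nonelementary}
Let $n\ge5$ and let $\Gamma$ be as above. Let $\Gamma'$ be any discrete M\"obius group with non-empty domain of discontinuity.

Then $\Gamma$ and a suitable conjugate of $\Gamma'$ generate a discrete group $\Delta\cong\Gamma*\Gamma'$, and some quasiconformal homeomorphism of $S^n$ commuting with $\Delta$ has no extension to a homeomorphism of $\ball$ commuting with $\Delta$.
\end{theorem}

\subsection{Continuous extension and orientations}

Let $\tau$ be the dilation $z\mapsto e^2z$ of $S^n=\IR^n\cup\{\infty\}$. Let $\cald$ be the group of diffeomorphisms of $\IR^n\setminus\{0\}$ commuting with $\tau$, with the $C^\infty$-topology. Its elements are bi-Lipschitz homeomorphisms of $S^n$, and each has a $\tau$-equivariant extension given by a simple formula, see Section~\ref{sec:cyclic}. The formula requires the choice of a generator of $\langle\tau\rangle$. The next result, proved in Section~\ref{sec:nil}, says that this choice cannot be avoided.

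Let $a$ be the inversion in the unit sphere composed with the reflection in a coordinate hyperplane. It preserves the orientation and satisfies $a\tau a=\tau^{-1}$.

\begin{theorem}[Extensions depend on an orientation]\label{the:continuous}
Let $n\ge6$. Give the homeomorphism group of $\ball$ the uniform topology.

Then there is no continuous map $E$ from $\cald$ to this group such that for all $f\in\cald$ the homeomorphism $E(f)$ extends $f$, commutes with $\tau$, and satisfies $E(afa)=aE(f)a$.
\end{theorem}

If $E$ is conformally natural and $f$ commutes with $\gamma$, then so does $E(f)$. Hence Theorems~\ref{the:main} and~\ref{the:continuous} imply

\begin{corollary}[No conformally natural extension]
Let $n\ge5$.

Then there is no conformally natural extension of the bi-Lipschitz homeomorphisms of $S^n$ to homeomorphisms of $\ball$. If naturality is required only for orientation preserving M\"obius transformations, there is still no such extension which is continuous for the uniform topologies.
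\end{corollary}

\subsection{The method and earlier work}

The idea behind Theorem~\ref{the:continuous} is taken from L\"uck--Steimle~\cite{LS}. Extending work of Bartels~\cite{Bartels}, they split off the part of algebraic $K$-theory which comes from virtually cyclic but not from finite subgroups. They describe this relative term by Nil-terms indexed by generators of infinite cyclic groups, and observe that duality interchanges the two generators. If generators can be chosen invariantly under inclusions and conjugations, a property they call orientability, then the relative term is an induced module and its Tate cohomology vanishes. Orientability also excludes infinite dihedral subgroups. Farrell--L\"uck--Steimle~\cite{FLS} show that its failure can obstruct approximate fibering.

Our obstructions to extension lie at the place where orientability fails. The obstruction in Theorem~\ref{the:continuous} is a Tate class of a Nil-term of pseudoisotopy theory. In Theorem~\ref{the:main} the inversion belongs to the group, and the obstruction lies in the relative term in $L$-theory, which is Cappell's $\UNil$-group. We use the idea of~\cite{LS} in Section~\ref{sec:nil}, but none of its theorems is needed in the proofs.

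Cappell~\cite{Cappell-sum} used $\UNil$ to construct fake copies of $\IR P^{4k+1}\#\IR P^{4k+1}$. Connolly--Ko\'zniewski~\cite{CK} and Connolly--Davis--Khan~\cite{CDK} used Nil- and $\UNil$-terms to construct exotic actions of crystallographic groups. The latter paper is the closest topological predecessor, and our Lemma~\ref{lem:finite} plays the role of its analysis of isovariant homotopy equivalences. In our situation the action on the ball remains the standard one, and the exotic information is carried by a map of the sphere. The diffeomorphisms of a collar used in Section~\ref{sec:nil} and the compactified cyclic quotient appear in the work of Farrell--Ontaneda~\cite{FO} on spaces of negatively curved metrics; see also Budney--Gabai~\cite{BG}. Freedman--Skora~\cite{FS} studied a different extension problem, for group actions on $S^3$ which are not conjugate to M\"obius actions.

\section{Virtually cyclic M\"obius groups}\label{sec:cyclic}

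We use the model $\ball=(\IR^n\times[0,\infty))\cup\{\infty\}$. Put $\Omega=\IR^n\setminus\{0\}$ and $\wt W=\ball\setminus\{0,\infty\}$. Sending $p=(z,h)$ to $(u,v)=(\log|p|,\,z/|p|)$ identifies $\wt W$ with $\IR\times D^n$ and $\Omega$ with $\IR\times S^{n-1}$.

Fix $0\le d\le n-1$ and write $v=(v',v'')\in\IR^d\times\IR^{n-d}$. Let $A(v',v'')=(v',-v'')$. For $k\in\IZ$ the M\"obius transformation $a_k(z,h)=e^{2k}(Az,h)/|p|^2$ is given by
\[
a_k(u,v)=(2k-u,\,Av).
\]
We have $a_1a_0=\tau$ and $\tau(u,v)=(u+2,v)$. The group $\Gamma_d=\langle a_0,a_1\rangle$ is discrete and infinite dihedral, and its involutions are the $a_k$. Its orientation character is
\begin{equation}\label{eq:w}
w(a_k)=(-1)^{n-d+1}.
\end{equation}
The element $a$ of the introduction is $a_0$ for $d=n-1$.

\begin{lemma}\label{lem:Lipschitz}
Every $f\in\cald$ extends to a bi-Lipschitz homeomorphism of $S^n$ fixing $0$ and $\infty$.
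\end{lemma}

\begin{proof}
The equation $f\tau=\tau f$ shows that $f$ extends continuously by fixing $0$ and $\infty$. It also gives $Df\circ\tau=Df$. Since $\Omega/\langle\tau\rangle$ is compact, the derivatives of $f$ and $f^{-1}$ are bounded. So $f$ is bi-Lipschitz on $\IR^n$. The same holds for $a_0fa_0\in\cald$, and $a_0$ is an isometry of the round sphere interchanging $0$ and $\infty$.
\end{proof}

The oriented case is elementary and presumably well known.

\begin{lemma}[The oriented case]\label{lem:oriented}
Let $\Gamma$ be an infinite discrete M\"obius group fixing both $0$ and $\infty$. Let $f$ be a homeomorphism of $S^n$ such that $f\Gamma f^{-1}$ is a M\"obius group.

Then $f$ extends to an equivariant homeomorphism of $\ball$.
\end{lemma}

\begin{proof}
We may assume that $f$ fixes $0$ and $\infty$. Then both groups consist of similarities. Let $\lambda(\gamma)$ be the ratio of the similarity $\gamma$. On $\Gamma$ the homomorphism $\lambda$ has finite kernel and infinite cyclic image. Hence $\lambda(f\gamma f^{-1})=\lambda(\gamma)^\kappa$ for a constant $\kappa$. We have $\kappa>0$, because $\lambda(\gamma)>1$ means that $\infty$ is attracting. Now take $F(z,h)=(f(z),h^\kappa)$.
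\end{proof}

For $f\in\cald$ we get the extension $(z,h)\mapsto(f(z),h)$, which is continuous in $f$. It singles out the attracting fixed point of the generator $\tau$. The generator $\tau^{-1}$ gives a second formula, and conjugation with $a$ interchanges the two.

\section{Nil-terms and involutions on the solid torus}\label{sec:nil}

\subsection{Pseudoisotopies}

Put $I=[0,1]$. For a compact manifold $X$ let $\Top_\partial(X)$ be the group of homeomorphisms fixing $\partial X$ pointwise. Let $C^{\Top}(X)$ be the group of homeomorphisms of $X\times I$ fixing $X\times\{0\}\cup\partial X\times I$ pointwise, and let $C(X)$ be its smooth version. Restriction to $X\times\{1\}$ is denoted by $\tp$. There is an exact sequence
\begin{equation}\label{eq:exact}
\pi_0\Top_\partial(X\times I)\to\pi_0C^{\Top}(X)\xrightarrow{\tp}\pi_0\Top_\partial(X).
\end{equation}

Put $\Lambda=\IF_2[t,t^{-1}]/\IF_2\cdot1$, with the involution $\iota(t^k)=t^{-k}$. We need the following special case of the theorem of Hatcher--Wagoner and of its duality formula, see~\cite{HW,Hatcher,Igusa}. For the comparison of the smooth and the topological case see~\cite{BLR}.

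\begin{theorem}[Hatcher--Wagoner]\label{the:HW}
Let $X$ be a compact connected smooth manifold of dimension at least $6$ with $\pi_1(X)=\langle t\rangle\cong\IZ$ and $\pi_2(X)=0$.
\begin{enumerate}[(i)]
\item There is an isomorphism $\Theta\colon\pi_0C(X)\to\Lambda$. It is natural for diffeomorphisms and for codimension zero embeddings of such manifolds which induce isomorphisms on $\pi_1$;
\item The map $\pi_0C(X)\to\pi_0C^{\Top}(X)$ is bijective;
\item If $K\in C(X\times I)$ and $\tp(K)$ is regarded as an element of $C(X)$, then $\Theta(\tp(K))=(1+\iota)\Theta(K)$.
\end{enumerate}
\end{theorem}

We have $\Lambda=t\IF_2[t]\oplus t^{-1}\IF_2[t^{-1}]$. The summands are the Nil-terms belonging to the two generators of $\pi_1(X)$, and $\iota$ interchanges them. So $\Lambda$ is an induced $\IZ/2$-module, as in~\cite{LS}, and
\[
\overline\Lambda:=\Lambda/(1+\iota)\Lambda\cong t\IF_2[t].
\]
A second involution which also interchanges the generators acts trivially on $\overline\Lambda$. All Tate cohomology groups of that action are therefore equal to $\overline\Lambda$. The obstruction will be the class of $t$.

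For the rest of this section let $n\ge6$ and $V=\wt W/\langle\tau\rangle=S^1\times D^n$. The inversion $a$ acts on $V$ and sends the generator $t$ of $\pi_1(V)$ to $t^{-1}$.

\begin{lemma}\label{lem:theta}
There is a homomorphism $\theta\colon\pi_0\Top_\partial(V)\to\overline\Lambda$ with $\theta(\tp(K))=[\Theta(K)]$ for all $K\in C(V)$. It is invariant under conjugation with $a$.
\end{lemma}

\begin{proof}
For $j\ge n$ every element of $\Top_\partial(S^1\times D^j)$ is homotopic to the identity relative to the boundary, since $S^1\times D^j$ is aspherical and its boundary is connected and carries the fundamental group. The topological structure set of $S^1\times D^{j+1}$ relative to the boundary is trivial, see~\cite{KS,Wall}. Applied to the homotopy, this shows that the element is the top of a topological pseudoisotopy. By Theorem~\ref{the:HW}~(ii) the map $\tp\colon\pi_0C(X)\to\pi_0\Top_\partial(X)$ is therefore surjective for $X=V$ and for $X=V\times I$.

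Suppose that $K\in C(V)$ lies in its kernel. By~\eqref{eq:exact} the class of $K$ comes from $\pi_0\Top_\partial(V\times I)$. So it is the class of $\tp(K')$ for some $K'\in C(V\times I)$, and $\Theta(K)\in(1+\iota)\Lambda$ by Theorem~\ref{the:HW}~(iii). Hence $\theta$ is well-defined. Invariance follows from $\Theta(aKa)=\iota\Theta(K)$.
\end{proof}

\subsection{Proof of Theorem~\ref{the:continuous}}

Put $X=\partial V=S^1\times S^{n-1}$. Identify $X\times I$ radially with the collar $\{1/2\le|v|\le1\}$ of $V$, such that $X\times\{1\}=\partial V$. Then $a$ acts on the collar by $a\times\id$.

For $H\in C(X)$ let $\widehat H$ be its extension to $V$ by the identity. It has a unique lift to $\wt W$ which is the identity on $\{|v|\le1/2\}$, and this lift commutes with $\tau$. Let $f_H\in\cald$ be its restriction to $\Omega$. The assignment $H\mapsto f_H$ is a continuous homomorphism with $f_{aHa}=af_Ha$.

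Suppose that $E$ exists. Since $E(f_H)$ commutes with $\tau$, it induces a homeomorphism of $V$, which we denote by the same symbol. It agrees with $\widehat H$ on $\partial V$. So we can define
\[
e(H)=\theta\bigl(\widehat H^{-1}\circ E(f_H)\bigr)\in\overline\Lambda.
\]
Since $E$ is continuous, $e(H)$ depends only on the path component of $H$. Lemma~\ref{lem:theta} and $E(afa)=aE(f)a$ imply $e(aHa)=e(H)$.

Choose $H\in C(X)$ with $\Theta(H)=t$, and $K\in C(X\times I)$ with $\Theta(K)=t$. Put $\Phi=\tp(K)\in C(X)$. Theorem~\ref{the:HW} gives
\[
\Theta(aHa\circ\Phi)=t^{-1}+(t+t^{-1})=t=\Theta(H).
\]
So $aHa\circ\Phi$ and $H$ lie in the same path component of $C(X)$. The diffeomorphism $\Phi$ of $X\times I$ is homotopic to the identity relative to the boundary, which implies $f_\Phi=\id$. We conclude
\[
e(H)=e(aHa\circ\Phi)=-\theta(\widehat\Phi)+e(aHa)=-\theta(\widehat\Phi)+e(H),
\]
so that $\theta(\widehat\Phi)=0$.

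On the other hand, $\widehat\Phi$ is the top of the extension of $K$ to $V$ by the identity. The inclusion of the collar induces an isomorphism on $\pi_1$, so $\theta(\widehat\Phi)=[t]\neq0$. This contradiction proves Theorem~\ref{the:continuous}.\qed

\section{The dihedral orbifold}\label{sec:orbifold}

From now on let $n\ge5$, $d\in\{0,1\}$, $m=n-d$ and $\Gamma=\Gamma_d$. Put $W=\wt W/\Gamma$ and $\partial W=\Omega/\Gamma$. If $d=0$, then $\partial W=\IR P^n\#\IR P^n$. The singular set $\Sigma\subset W$ consists of two points if $d=0$, and of two arcs if $d=1$.

For $0<r\le1/3$ define
\[
\wt T_r=\bigcup_{k\in\IZ}\bigl\{(u,v)\in\wt W \bigm| (u-k)^2+|v''|^2\le r^2\bigr\}.
\]
After dividing $v'$ by $(1-|v''|^2)^{1/2}$, the $k$-th piece becomes the product of $D^d$ with an $(m+1)$-ball of radius $r$. The involution $a_k$ acts on it by $\id\times(-\id)$, and the piece meets $\Omega$ in the part lying over $\partial D^d$. The images $T_r\subset W$ form a neighborhood basis of $\Sigma$. Let $Y_r$ be the closure of $W\setminus T_r$ and put
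\[
Y=Y_{1/4},\qquad N=Y\cap\partial W,\qquad P=Y\cap T_{1/4}.
\]
Then $Y$ is a compact $(n+1)$-manifold with $\partial Y=N\cup P$, and $P$ consists of two copies of $D^d\times\IR P^m$.

Preimages in $\wt W$ are denoted by a tilde. The components of $\wt P$ are copies $\wt P_k$ of $D^d\times S^m$ with stabilizer $\langle a_k\rangle$. Shrinking $v'$ to zero retracts $\wt Y$ onto the complement of a row of open balls in $\IR\times D^m$. So $\wt Y$ is homotopy equivalent to a wedge of $m$-spheres, one for each $\wt P_k$. Both $\wt Y$ and $\wt N$ are simply connected, and $\pi_1(N)=\pi_1(Y)=\Gamma$.

Call $g\in\cald$ \emph{admissible} if it commutes with $\Gamma$ and is the identity on $\Omega\cap\wt T_{1/3}$. Call it \emph{extendable} if it extends to a homeomorphism of $\ball$ commuting with $\Gamma$. Each of the two conditions defines a subgroup of $\cald$.

\begin{lemma}[Removing the singular set]\label{lem:remove}
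Let $g$ be admissible and extendable.

Then there is a $\Gamma$-homeomorphism $G\colon\wt Y\to\wt Y$ which agrees with $g$ on $\wt N$ and maps $\wt P$ onto $\wt P$.
\end{lemma}

\begin{proof}
An equivariant extension induces a homeomorphism $F$ of $W$ which preserves each component of $\Sigma$ and is the identity on $\partial W\cap T_{1/3}$. Choose $1/3=r_1>r_2>r_3>r_4$ such that each of the sets
\[
F(T_{r_1})\supset T_{r_2}\supset F(T_{r_3})\supset T_{r_4}
\]
is a neighborhood of the next one. Let $Q_1,Q_2,Q_3$ be the closures of the successive differences. They are cobordisms between the frontiers of the four sets. Their sides $Q_i\cap\partial W$ are empty if $d=0$, and are the standard products $\partial P\times[r_{i+1},r_i]$ if $d=1$.

Both $Q_1\cup Q_2$ and $Q_2\cup Q_3$ are products, compatibly with the sides. So $Q_2$ has a left and a right inverse. It is therefore an invertible cobordism and in particular an $h$-cobordism, see for instance~\cite{HJ}. Its components have dimension $n+1\ge6$ and fundamental group $\IZ/2$, and $\Wh(\IZ/2)=0$. The topological $s$-cobordism theorem~\cite{KS} yields a homeomorphism from $Q_2$ to the closure of $T_{r_2}\setminus T_{r_3}$ which is the identity on the frontier of $T_{r_2}$ and on the side.

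Extend it by the identity of $Y_{r_2}$ to a homeomorphism $F(Y_{r_3})\to Y_{r_3}$. Its composite with $F$ is a homeomorphism of $Y_{r_3}$ which is induced by $g$ on $Y_{r_3}\cap\partial W$. Conjugating with a radial homeomorphism $Y_{r_3}\to Y$ supported in $T_{1/3}$, we obtain a homeomorphism of $Y$ which is induced by $g$ on $N$. It preserves $\partial Y$ and hence $P$.

Since $\wt N$ is connected, there is a lift $G$ agreeing with $g$ on $\wt N$. For $\gamma\in\Gamma$ the deck transformation $G\gamma G^{-1}$ agrees with $\gamma$ on $\wt N$. So $G$ is equivariant.
\end{proof}

The next lemma says that homotopy theory contributes only finitely many possibilities. The reason is that the relevant homotopy groups of $Y$ are induced from the finite subgroups of $\Gamma$.

\begin{lemma}[Finiteness]\label{lem:finite}
Let $g$ be admissible. Consider the $\Gamma$-maps $\psi\colon\wt Y\to\wt Y$ which agree with $g$ on $\wt N$ and restrict to a homeomorphism of $\wt P$.

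Then these maps fall into finitely many classes with respect to $\Gamma$-homotopies of the pair $(\wt Y,\wt P)$ which are stationary on $\wt N$.
\end{lemma}

\begin{proof}
We use the following consequence of equivariant obstruction theory. Let $(\wt X,\wt X_0)$ be a free equivariant $CW$-pair with finite quotient $(X,X_0)$, and let $Z$ be a simply connected space with an action of the same group. Then a given equivariant map $\wt X_0\to Z$ has at most $\prod_j|H^j(X,X_0;\pi_j(Z))|$ equivariant extensions up to equivariant homotopy relative to $\wt X_0$. The coefficients are twisted by the action on $Z$.

The components $\wt P_k$ have distinct stabilizers, so $\psi$ preserves each of them. Its restriction to $\wt P$ is determined by the restrictions to $\wt P_0$ and $\wt P_1$.If $d=0$, these are self-maps of $S^m$ of degree $\pm1$ which commute with the antipodal map. Such maps are classified up to equivariant homotopy by their degree, since $H^m(\IR P^m;\pi_m(S^m))\cong\IZ$ injects into $H^m(S^m;\IZ)$. If $d=1$, they are self-maps of $D^1\times S^m$ fixing the boundary. The groups to be considered are then
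\[
H^{m-1}(\IR P^m;\pi_m(S^m))\cong H_1(\IR P^m;\IZ)\quad\text{and}\quad H^m(\IR P^m;\pi_{m+1}(S^m)),
\]
and both are finite. So in both cases there are only finitely many classes of restrictions to $\wt P$.

By homotopy extension it remains to count maps with a fixed restriction to $\partial\wt Y$. It suffices to show that $H^j(Y,\partial Y;\pi_j(\wt Y))$ is finite for $m\le j\le n+1$. Since $n\ge5$, we have $n+1\le2m-2$. In this range the homotopy groups of a wedge of $m$-spheres are the direct sums of those of the spheres. So the inclusions of the $\wt P_k$ give an isomorphism of $\IZ\Gamma$-modules
\[
\pi_j(\wt Y)\cong\bigoplus_{k=0,1}\ind_{\langle a_k\rangle}^\Gamma\pi_j(S^m).
\]
Put $i=n+1-j$. Then $i\le d+1<m$, so the $i$-th homology of $Y$ with any coefficients is that of $\Gamma$. Poincar\'e duality and Shapiro's lemma give
\[
H^j\bigl(Y,\partial Y;\pi_j(\wt Y)\bigr)\cong H_i\bigl(\Gamma;\pi_j(\wt Y)\otimes\IZ^w\bigr)\cong\bigoplus_{k=0,1}H_i\bigl(\langle a_k\rangle;\pi_j(S^m)\otimes\IZ^w\bigr).
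\]
For $j>m$ the right side is finite because $\pi_j(S^m)$ is a stable stem of positive degree. For $j=m$ it is finite because $i=d+1>0$ and $\langle a_k\rangle$ is finite.
\end{proof}

\section{The relative term in $L$-theory}\label{sec:relative}

\subsection{The relative term}

Recall that $\Wh(\IZ/2*\IZ/2)=0$ by Stallings~\cite{Stallings}, so that simple and free $L$-groups agree for all groups occurring below. The splitting in the next theorem is due to Cappell~\cite{Cappell-unil}. The computation is due to Cappell, Connolly--Davis~\cite{CD} and Banagl--Ranicki~\cite{BR}. See~\cite{BDK} for a summary which includes the case $\varepsilon=-1$.

\begin{theorem}[The relative term of the infinite dihedral group]\label{the:UNil}
Let $w\colon\Gamma\to\{\pm1\}$ take the same value $\varepsilon$ on $a_0$ and $a_1$.

Then $L_j(\IZ\Gamma,w)$ contains the torsion group $\UNil_j(\IZ;\IZ^\varepsilon,\IZ^\varepsilon)$ as a direct summand. This summand is infinite if $\varepsilon=1$ and $j\equiv2,3\bmod4$, and if $\varepsilon=-1$ and $j\equiv0,1\bmod4$.
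\end{theorem}

This summand is the relative term for the passage from finite to virtually cyclic subgroups, compare~\cite{Bartels,CDK}. We now fix
\[
d=0\quad\text{for } n\equiv1,2\bmod4,\qquad\qquad d=1\quad\text{for } n\equiv0,3\bmod4.
\]
By~\eqref{eq:w} we get $\varepsilon=1$ for $n\equiv0,1\bmod 4$, and $\varepsilon=-1$ for $n\equiv2,3\bmod 4$. So in every case
\[
U:=\UNil_{n+2}(\IZ;\IZ^\varepsilon,\IZ^\varepsilon)\subseteq L_{n+2}(\IZ\Gamma,w)
\]
is an infinite torsion group.

Let $\cals$ be the topological structure set of the triad $(Y;N,P)$ relative to $N$. Its elements are represented by homotopy equivalences of manifold triads $(Y';N',P')\to(Y;N,P)$ which restrict to a homeomorphism $N'\to N$. The class does not change under homeomorphisms of the source, or under homotopies of triads which are stationary on $N'$. The group $L_{n+2}(\IZ\Gamma,w)$ acts on $\cals$ by Wall realization.

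\begin{lemma}\label{lem:finite_to_one}
The map $U\to\cals$, $x\mapsto x\cdot[\id_Y]$, has finite fibers.
\end{lemma}

\begin{proof}
Since $\dim Y\ge6$, we have the surgery exact sequence, see~\cite[Chapter~10]{Wall} and~\cite{KS},
\[
\bigl[(Y\times I)/(Y\times\partial I\cup N\times I),\,G/\!\Top\bigr]\xrightarrow{\ \sigma\ }L_{n+2}\bigl(\pi_1(P)\to\pi_1(Y)\bigr)\longrightarrow\cals.
\]
Here $\pi_1(P)$ stands for the fundamental groupoid, and $\sigma$ is a homomorphism whose image is the stabilizer of $[\id_Y]$. The group $L_{n+2}(\IZ\Gamma,w)$ acts through its map to the relative $L$-group.

The source of $\sigma$ is finitely generated, since $Y$ is compact and the homotopy groups of $G/\!\Top$ are finitely generated. The kernel of the map from $L_{n+2}(\IZ\Gamma,w)$ to the relative $L$-group is a quotient of the sum of two $L$-groups of $\IZ[\IZ/2]$. These are finitely generated by~\cite[Chapter~13A]{Wall}. Hence the stabilizer of $[\id_Y]$ in $L_{n+2}(\IZ\Gamma,w)$ is a finitely generated abelian group. Its intersection with the torsion group $U$ is finite.
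\end{proof}

\subsection{Realization on the sphere at infinity}

Let $N_1\subset N$ be obtained from $Y_{1/3}\cap\partial W$ by deleting the interior of a small smooth ball. This is a compact smooth $n$-manifold, and the inclusion $N_1\subset Y$ induces an isomorphism on $\pi_1$.

\begin{lemma}\label{lem:realize}
Let $x\in U$.

Then there are an admissible $f_x\in\cald$ and a $\Gamma$-map $h_x\colon\wt Y\to\wt Y$ with the following properties:
\begin{enumerate}[(i)]
\item $h_x$ agrees with $f_x$ on $\wt N$ and with the identity on $\wt P$;
\item The induced map $Y\to Y$ represents $x\cdot[\id_Y]\in\cals$;
\item $f_x$ is the identity on a non-empty open subset of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the smooth realization theorem~\cite[Theorems~5.8 and~6.5]{Wall} to $N_1\times I$, which has dimension $n+1\ge6$. It gives a normal cobordism relative to the boundary, with surgery obstruction $x$, from the identity to a simple homotopy equivalence $\varphi\colon M\to N_1\times I$. Here $\partial M=\partial(N_1\times I)$ and $\varphi$ is the identity near the boundary.

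Thus $M$ is a smooth relative $s$-cobordism. There is a diffeomorphism $\beta\colon N_1\times I\to M$ which is the identity near $N_1\times\{0\}\cup\partial N_1\times I$. The self-map $\varphi\circ\beta$ of $N_1\times I$ is the identity there as well, and it restricts to a diffeomorphism of $N_1\times\{1\}$.

Embed $N_1\times I$ in $Y\setminus P$ as a collar, with $N_1\times\{1\}=N_1$. Extend $\varphi\circ\beta$ by the identity to $Y$, and extend the normal cobordism by a product. Since $\pi_1(N_1)\to\pi_1(Y)$ is an isomorphism, the resulting self-map of $Y$ represents $x\cdot[\id_Y]$.

Let $h_x$ be its lift which is the identity outside the preimage of the collar. It is equivariant. Its restriction to $\wt N_1$, extended by the identity, is a diffeomorphism $f_x$ of $\Omega$. It is admissible and satisfies~(iii).
\end{proof}

\subsection{Proof of Theorem~\ref{the:main}}

Fix $y\in U$. We claim that $f_y^{-1}f_x$ is extendable for only finitely many $x\in U$.

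For each such $x$, Lemma~\ref{lem:remove} provides a $\Gamma$-homeomorphism $G_x$ of $\wt Y$ which agrees with $f_y^{-1}f_x$ on $\wt N$. Put
\[
\psi_x=h_x\circ G_x^{-1}\colon\wt Y\to\wt Y.
\]
This map agrees with $f_y$ on $\wt N$ and restricts to a homeomorphism of $\wt P$. By Lemma~\ref{lem:finite} the maps $\psi_x$ lie in finitely many homotopy classes. Hence they represent only finitely many elements of $\cals$.

But $\psi_x$ differs from $h_x$ by a homeomorphism of the source, so it represents $x\cdot[\id_Y]$. The claim now follows from Lemma~\ref{lem:finite_to_one}.

Since $U$ is infinite, the maps $f_x$ lie in infinitely many different cosets of the group of extendable maps. In particular some $f=f_x$ is not extendable. Every $f_x$ is bi-Lipschitz by Lemma~\ref{lem:Lipschitz}, and preserves the orientation by Lemma~\ref{lem:realize}~(iii). For $n\equiv0,1\bmod4$ we have $\varepsilon=1$, so that $\Gamma$ preserves the orientation. This proves Theorem~\ref{the:main}.\qed

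\begin{remark}
By Lemma~\ref{lem:oriented} the map $f$ has an extension which commutes with the subgroup $\langle\tau\rangle$ of index two. By coning from a fixed point it also has an extension which commutes with any given finite subgroup of $\Gamma$. So the obstruction is invisible on the finite subgroups and on the infinite cyclic subgroups.
\end{remark}

\section{Non-elementary groups}\label{sec:nonelementary}

\begin{proof}[Proof of Theorem~\ref{the:nonelementary}]
Let $f=f_x$ be a non-extendable map as above, and let $Z\subset S^n$ be its support. By Lemma~\ref{lem:realize}~(iii) we can choose closed round balls $B\subset\inte B^+\subset\Omega$ such that $B^+$ is disjoint from $Z$ and from its own translates under $\Gamma\setminus\{1\}$. Since $\Gamma'$ has non-empty domain of discontinuity, some closed round ball is disjoint from its translates under $\Gamma'\setminus\{1\}$. After conjugating $\Gamma'$, we may assume that this ball is $S^n\setminus\inte B$.

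Then the non-trivial elements of $\Gamma'$ map $S^n\setminus\inte B$ into $\inte B$, and those of $\Gamma$ map $B$ into its complement. By Klein's combination theorem $\Delta=\langle\Gamma,\Gamma'\rangle$ is discrete and is the free product. The set $Z$ is $\Gamma$-invariant and disjoint from $\Gamma\cdot B$. Applying a reduced word letter by letter, we get
\[
\delta Z\subset\Gamma\cdot\inte B\qquad\text{for }\delta\in\Delta\setminus\Gamma.
\]
So the conjugates $\delta f\delta^{-1}$, for $\delta\in\Delta/\Gamma$, have pairwise disjoint compact supports.

All finite products of distinct such conjugates are quasiconformal with the same dilatation bound as $f$, and they are the identity on $\inte B^+\setminus B$. They converge pointwise to the infinite product $f'$. By the compactness theorem for quasiconformal maps~\cite{Vaisala}, $f'$ is a quasiconformal homeomorphism. It commutes with $\Delta$, because conjugation permutes the factors.

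The homeomorphism $g=f^{-1}f'$ commutes with $\Gamma$ and is the identity outside $\Gamma\cdot\inte B$. Let $\widehat B\subset\ball$ be the closed half-space with $\widehat B\cap S^n=B$. It is an $(n+1)$-ball. The restriction of $g$ to $B$ and the identity of the bounding hyperplane define a homeomorphism of its boundary, which we extend to $\widehat B$ by coning. We transport this extension to the translates of $\widehat B$ under $\Gamma$ and use the identity elsewhere. These translates are disjoint and their diameters tend to zero. So we obtain a homeomorphism of $\ball$ which extends $g$ and commutes with $\Gamma$.

If $f'$ had a homeomorphic extension commuting with $\Delta$, then $f=f'g^{-1}$ would have one commuting with $\Gamma$. This contradicts the choice of $f$.
\end{proof}

\end{document}
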